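# Scaling limits of random planar maps with large central charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random planar maps with $n$ edges, weighted by the power $-c/2$ of the determinant of their Laplacian. For integer $c$ this is a discretization of Polyakov's string in $\mathbb R^c$, and it has been predicted since the 1980s that such surfaces degenerate into branched polymers when $c>1$. We prove the prediction for every $c\ge6$. The string susceptibility exponent is $1/2$, the maps rescaled by $n^{-1/2}$ converge to Aldous' Brownian tree, and the embedded surfaces rescaled by $n^{-1/4}$ converge to the Brownian snake. With a suitable constant weight per face, the same holds for every $c\ge4$. We also prove that random plaquette surfaces in $\mathbb Z^d$ converge to the Brownian tree when $d$ is large. The proofs show that the simply generated tree of blocks does not condense. The main tool is a lower bound for weighted spanning trees of 3-connected maps.

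## 1. Introduction

Throughout, a planar map is a finite connected multigraph, with loops allowed, drawn without crossings on the oriented sphere and considered up to deformation. All maps are rooted at an oriented edge, and $\mathcal M_n$ is the set of maps with $n$ edges. For a map $\mathbf m$, let $|\mathbf m|$ be its number of edges and $r(\mathbf m)$ its cycle rank, which is the number of faces minus one. Let $\tau(\mathbf m)$ be its number of spanning trees, that is, the determinant of its reduced Laplacian.

A uniform element of $\mathcal M_n$, with distances divided by a multiple of $n^{1/4}$, converges to the Brownian map of Le Gall [23] and Miermont [26]; see [8]. Other limits appear when large faces are favoured. One finds the stable carpets and gaskets of [24, 12]. One also finds Aldous' Brownian tree, which Janson and Stefánsson [21] obtained when a single face has degree of order $n$ (see [25] for prescribed degrees).

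Janson and Stefánsson end by asking how universal the tree limit is. Their question concerns face weights, but the collapse of surfaces into trees was first predicted for a weight of another kind, and there it has remained unproved. For $c\in\mathbb R$ and $u>0$, put

$$W(\mathbf m)=u^{r(\mathbf m)}\,\tau(\mathbf m)^{-c/2},\qquad Z_n=\sum_{\mathbf m\in\mathcal M_n}W(\mathbf m),\tag{1.1}$$

and let $M_n\in\mathcal M_n$ have law $W/Z_n$. Given $M_n$, let $X_n$ be the Gaussian free field with values in $\mathbb R^d$. It vanishes at the root vertex $o$, and its law is proportional to

$$\exp\Big(-\frac12\sum_{\text{edges }vv'}|X(v)-X(v')|^2\Big)\prod_{v\ne o}\frac{dX(v)}{(2\pi)^{d/2}}.\tag{1.2}$$

The total mass of (1.2) is $\tau^{-d/2}$. Thus for $c=d$ the pair $(M_n,X_n)$ is the random surface of Ambjørn, Durhuus and Fröhlich [4], David [13], and Kazakov, Kostov and Migdal [22], with general maps in place of triangulations. The number $c$ is called the central charge. The usual choice of $u$ is $1$; other values correspond to other normalizations of $dX(v)$.

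The *branched polymer conjecture* says that $M_n$ is tree-like for every $c>1$; see [5, 14], and [19, 9] for probabilistic accounts. Tree limits have been obtained for related models. Bhatia, Gwynne and Sung [9] treat a map built from supercritical Liouville quantum gravity. Feng [16] and the preprint [27] treat critical Fortuin–Kasteleyn maps with $q>4$. For (1.1) itself, we know of no earlier scaling limit for any $c>0$.

We consider two cases, where $u_0(c)>0$ is a sufficiently small constant.

- **(A)** $u=1$ and $c\ge6$.
- **(B)** $\min(u,1/u)\le u_0(c)$ and $c\ge4$.

Let $\mathbf e$ be a normalized Brownian excursion and put
$$\delta_{\mathbf e}(t,t')=\mathbf e(t)+\mathbf e(t')-2\min_{[t\wedge t',\,t\vee t']}\mathbf e.$$
The Brownian tree $\mathcal T_{\mathbf e}$ is the quotient of $[0,1]$ by $\{\delta_{\mathbf e}=0\}$. Given $\mathbf e$, the head of the Brownian snake is the continuous centred Gaussian process $\zeta:[0,1]\to\mathbb R^d$ with $\zeta(0)=0$ and independent coordinates, whose increments have variance $\delta_{\mathbf e}(t,t')$. Write $d_n$ for the graph distance in $M_n$ and $R_n$ for the effective resistance.

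**Theorem 1.1.** *In cases* (A) *and* (B) *there are constants $a,b,C,\mu\in(0,\infty)$ with the following properties.*

1. *$Z_n\sim C\mu^n n^{-3/2}$.*
2. *There is a step function $v_n:[0,1]\to V(M_n)$, determined by $M_n$ and spending time $\deg(v)/2n$ at each vertex $v$, such that for every $d\ge1$*
$$\Big(\frac{d_n(v_n(t),v_n(t'))}{\sqrt n},\ \frac{R_n(v_n(t),v_n(t'))}{\sqrt n},\ \frac{X_n(v_n(t))}{n^{1/4}}\Big)\longrightarrow\big(a\,\delta_{\mathbf e}(t,t'),\ b\,\delta_{\mathbf e}(t,t'),\ \sqrt b\,\zeta(t)\big)$$
*in distribution, for the uniform norm in $(t,t')$.*

Part 1 says that the string susceptibility exponent is $1/2$. By part 2, $(M_n,n^{-1/2}d_n)$ with its degree measure converges to $(\mathcal T_{\mathbf e},a\delta_{\mathbf e})$ in the Gromov–Hausdorff–Prokhorov topology. Moreover, the mass distribution of the embedded surface converges, up to scale, to the integrated super-Brownian excursion [3]. The theorem falls short of the full conjecture: for $u=1$ the range $1<c<6$ remains open.

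Our second result concerns an older model, due to Weingarten [30]. A *plaquette surface* is a rooted planar quadrangulation together with a function from its vertices to $\mathbb Z^d$. The function must send the root edge to $(0,e_1)$, and the four corners of each face, in cyclic order, to the four corners of a unit square. Durhuus, Fröhlich and Jonsson [15] derived the branched polymer exponents of plaquette surfaces under the hypothesis that the susceptibility diverges. In high dimension no hypothesis is needed.

**Theorem 1.2.** *There is $d_0$ such that the following holds for $d\ge d_0$, as $n\to\infty$ through even values. The number of plaquette surfaces with $n$ faces is asymptotic to $C\mu^nn^{-3/2}$. A uniformly chosen one, with the graph distance of its quadrangulation divided by $\sqrt n$, converges in distribution to $(\mathcal T_{\mathbf e},a\delta_{\mathbf e})$ in the Gromov–Hausdorff topology. The positive constants $a,C,\mu$ depend on $d$.*

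As in [21], the proofs turn on condensation in a simply generated tree, but its role is reversed. Here the tree describes the blocks of the map. For uniform maps it condenses and produces a giant block [7, 1]. When it is strictly outside the condensed phase, a tree limit follows, as shown by Stufler [28] and by Fleurat and Salvy [17]. What is new is the proof that the determinant prevents condensation, although the block weights cannot be computed.

Section 2 describes the tree of blocks and states the required condition. Section 3 contains the inequality for spanning trees, and Section 4 uses it to verify the condition. Theorems 1.1 and 1.2 are proved in Sections 5 and 6. Section 7 has concluding remarks, and the Appendix lists six numerical sums.

## 2. Blocks and simply generated trees

A *block* is a map with at least one edge which is not the union of two submaps that each have an edge and that meet in a single vertex. Tutte [29] showed that a map with at least one edge is obtained, in exactly one way, from a block $\mathbf b$ by inserting a map into each of its $2|\mathbf b|$ corners. An inserted map may be a single vertex.

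Iterating, we encode $\mathbf m\in\mathcal M_n$ by a plane tree with $2n+1$ nodes, in which each node with $2k>0$ children carries a block with $k$ edges. The weight (1.1) is the product of the weights of these blocks. Let $b_k$ be the total weight of the blocks with $k$ edges, and put

$$B(x)=1+\sum_{k\ge1}b_kx^k,\qquad \Psi(x)=\sum_{k\ge1}(2k-1)b_kx^k .$$

**Proposition 2.1.** *In cases* (A) *and* (B) *there is $x>0$ such that*
$$B(x)<\infty\quad\text{and}\quad\Psi(x)>1.\tag{2.1}$$

The proof is given in Section 4. Under (2.1) there is $x_*<x$ with $\Psi(x_*)=1$. With $b_0=1$, the law
$$\mathbb P(\xi=2k)=b_kx_*^k/B(x_*)$$
has mean $1$ and a finite exponential moment. Let $\mathbf t$ be a Galton–Watson tree with this offspring law. Give each node with $2k>0$ children an independent block with $k$ edges, chosen with probability proportional to $W$. The decorated tree $\mathbf t_n$ which encodes $M_n$ is then distributed as $\mathbf t$ conditioned to have $2n+1$ nodes.

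Write $\Xi_j$ for a sum of $j$ independent copies of $\xi$. The cycle lemma and the local limit theorem (see [20]) give

$$\frac{Z_n\,x_*^n}{B(x_*)^{2n+1}}=\mathbb P(\mathbf t\text{ has }2n+1\text{ nodes})=\frac{\mathbb P(\Xi_{2n+1}=2n)}{2n+1}\sim C'n^{-3/2}.\tag{2.2}$$

This is part 1 of Theorem 1.1.

## 3. Networks and a useful inequality

From now on $s=c/2$. A *network* is obtained from a block with at least two edges by deleting the root edge, whose ends are called the poles. By [29], every network is of exactly one of the following types, and each construction is a bijection.

- A single edge.
- A *series* network: $j\ge2$ networks, none of them series, joined in series.
- A *parallel* network: $j\ge2$ networks, none of them parallel, joined in parallel.
- A *polyhedral* network: take a rooted 3-connected map $G$ with $k\ge6$ edges, delete its root edge $e_0$, and replace every other edge $e$ by a network $N_e$.

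A 3-connected map is simple, has minimum degree at least three, and has a 3-connected dual. Let $c_k$ count these maps, and put $h(z)=\sum_{k\ge6}c_kz^{k-1}$. The decomposition shows that the unweighted generating function $Y(x)$ of networks satisfies
$$Y=x+\frac{2Y^2}{1+Y}+h(Y).$$
Tutte's enumeration gives $\sum_{\mathbf b}(4/27)^{|\mathbf b|}=1/3$, and there are two blocks with one edge. Hence $Y(4/27)=1/4$, and

$$h(1/4)=\frac14-\frac4{27}-\frac1{10}=\frac1{540}.\tag{3.1}$$

For a network $N$, let $T(N)$ be its number of spanning trees. Let $F(N)$ be its number of spanning forests with two components, one containing each pole. For $x>0$ and $q\in[0,1]$, define

$$D(q)=\sum_N x^{|N|}u^{r(N)}\big(T(N)^{1-q}F(N)^q\big)^{-s}.$$

Let $S(q)$, $P(q)$ and $H(q)$ be the parts of this sum coming from series, parallel and polyhedral networks, so that $D=x+S+P+H$. All these functions are log-convex in $q$. The block corresponding to $N$ has $T+F\ge\sqrt{TF}$ spanning trees. Therefore

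$$D(1/2)<\infty\quad\text{implies}\quad B(x)<\infty.\tag{3.2}$$

Put $g(q)=q^{-q}$ for $q\le1/2$, and $g(q)=g(1-q)$ for $q\ge1/2$.

**Lemma 3.1.** *Let $u\le1$, $s\ge0$ and $q\in[0,1]$. Then*

$$S(q)\le\sum_{j\ge2}j^{-sq}\big(x+P(q/j)+H(q/j)\big)^j,\tag{3.3}$$

$$P(q)\le\sum_{j\ge2}u^{j-1}D\big(1-(1-q)/j\big)^j,\tag{3.4}$$

$$H(q)\le\sum_{k\ge6}c_ku^{k/3}z^{k-1},\qquad\text{where } z=\sup_{1/3\le q'\le2/3}g(q')^{-s}D(q').\tag{3.5}$$

*The inequalities remain true if the networks on the left are restricted to have at most $n$ edges, and those on the right at most $n-1$ edges.*

The last inequality needs a lower bound for weighted spanning trees. For a connected graph $K$ and positive numbers $T_e,F_e$, write
$$\mathcal Z_K=\sum_{\text{spanning trees }t}\ \prod_{e\in t}T_e\prod_{e\notin t}F_e.$$
The next proof combines the entropy inequality of Anari, Oveis Gharan and Vinzant [6] with Fujishige's base of minimal norm [18]. We include the short arguments for both.

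**Lemma 3.2.** *Let $G$ be a 3-connected map, and let $K$ be $G\setminus e_0$ or $G/e_0$. There are numbers $q_e\in[1/3,2/3]$, depending only on $K$, such that for all positive $T_e,F_e$,*
$$\mathcal Z_K\ge\prod_{e\in K}g(q_e)\,T_e^{1-q_e}F_e^{q_e}.\tag{3.6}$$
*Furthermore, for every $\theta$, the sum of $q_e$ over the set $\{e:q_e>\theta\}$ equals the cycle rank of that set.*

*Proof.* Among all random spanning trees $t$ of $K$, choose one for which the marginals $p_e=\mathbb P(e\in t)$ minimize $\sum p_e^2$. Put $q_e=1-p_e$.

Let $A$ be a set of the form $\{e:q_e>\theta\}$. We claim that $t\cap A$ is almost surely a maximal forest of $A$. Otherwise there are a tree $t$ of positive probability and an edge $e\in A\setminus t$ such that the cycle in $t+e$ contains an edge $e'\notin A$. Since $p_e<p_{e'}$, moving a little probability from $t$ to $t+e-e'$ decreases $\sum p_e^2$. This proves the claim, and with it the last assertion of the lemma.

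Every edge set $A$ of $K$ satisfies $|A|\le3\operatorname{rank}(A)$, where the rank is the size of a maximal forest. For $G\setminus e_0$ this holds because $G$ is simple and planar. For $G/e_0$, use in addition that a connected subgraph of $G$ with $v$ vertices which contains $e_0$ has at most $3(v-2)$ other edges. Applying the claim to the set $A$ on which $p_e$ is smallest, we obtain
$$\min_e p_e=\operatorname{rank}(A)/|A|\ge1/3.$$
The complement of $t$ is a random spanning tree of the dual of $K$. It minimizes $\sum q_e^2$, because $\sum p_e$ is fixed. That dual is $G^*/e_0$ or $G^*\setminus e_0$, so also $\min_e q_e\ge1/3$.

Next consider any connected planar graph $K'$ with a random spanning tree $t$ whose marginals $p_e$ lie in $(0,1)$. By the matrix-tree theorem, the spanning tree polynomial $Q(y)$ of $K'$ is the determinant of a positive semidefinite matrix which is linear in $y\ge0$. Hence $\log Q$ is concave. The random vector $(y_e\mathbf 1_{\{e\in t\}}/p_e)_e$ has mean $y$, so Jensen's inequality gives
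$$\log Q(y)\ge\mathbb E\sum_{e\in t}\log(y_e/p_e)=\sum_ep_e\log(y_e/p_e).$$
Take $y_e=T_e/F_e$, and then repeat the argument in the dual graph. We get

$$\mathcal Z_{K'}\ge\prod_e p_e^{-p_e}T_e^{p_e}F_e^{q_e}\qquad\text{and}\qquad\mathcal Z_{K'}\ge\prod_e q_e^{-q_e}T_e^{p_e}F_e^{q_e}.\tag{3.7}$$

Finally let $A=\{e:q_e>1/2\}$. A maximal forest of $A$ and a spanning tree of $K/A$ together form a spanning tree of $K$. Thus $\mathcal Z_K$ is at least $\mathcal Z_{K/A}$ times the product of $\mathcal Z$ over the components of $A$. By the claim, $t$ induces random spanning trees of all these graphs, with marginals $p_e$. Apply the first bound in (3.7) to the components of $A$ and the second to $K/A$. This gives (3.6). ∎

*Proof of Lemma 3.1.* For $j$ networks in series, $T=\prod T_i$ and $F=T\sum F_i/T_i$. The inequality of arithmetic and geometric means gives
$$T^{1-q}F^q\ge j^q\prod_iT_i^{1-q/j}F_i^{q/j}.$$
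Summing over the components proves (3.3). For networks in parallel, the roles of $T$ and $F$ are exchanged and the cycle rank increases by $j-1$. This proves (3.4).

For a polyhedral network, $T=\mathcal Z_{G\setminus e_0}$ and $F=\mathcal Z_{G/e_0}$, with $T_e=T(N_e)$ and $F_e=F(N_e)$. Its cycle rank is $k-|V(G)|+\sum r(N_e)$, and $k-|V(G)|\ge k/3$. The numbers $q_e$ in Lemma 3.2 do not depend on the networks $N_e$, so we can sum over each $N_e$ separately. The contribution of $G$ to $H(0)$, or to $H(1)$, is therefore at most
$$u^{k-|V(G)|}\prod_{e\ne e_0}g(q_e)^{-s}D(q_e).\tag{3.8}$$
This proves (3.5) for $q=0,1$, and log-convexity gives it for all $q$. In every case the components have fewer edges than the network itself, which proves the last assertion. ∎

## 4. Absence of condensation

In this section we prove Proposition 2.1. Upper bounds are obtained by induction on the maximal number of edges allowed in a network, using the last assertion of Lemma 3.1. We suppress this truncation from the notation.

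### 4.1. The case $u=1$

**Lemma 4.1.** *If $u=1$ and $(s,x)$ is $(3,\,0.437)$ or $(4,\,0.5)$, then $B(x)<\infty$.*

*Proof.* Put $y=x+0.002$ and
$$f(q)=0.134\cdot0.365^{\,2q-1},\qquad \Phi(q)=\sum_{j\ge2}j^{-sq}\big(y+f(1-q/j)\big)^j .$$
For both pairs $(s,x)$, the Appendix shows that
$$\Phi(1/3)\le0.2,\qquad\Phi(1/2)\le f(1/2)=0.134,\qquad\Phi(1)\le f(1)=0.04891.\tag{4.1}$$
Since $\Phi$ is log-convex and $\log f$ is affine, $\Phi\le f$ on $[1/2,1]$. In particular $\Phi(2/3)\le0.096$.

We next check that
$$y+\Phi(q)+\Phi(1-q)\le g(q)^s/4\qquad\text{for }1/3\le q\le2/3.\tag{4.2}$$
Both sides are symmetric about $1/2$. On $[1/3,1/2]$ the left side is log-convex and the right side is log-concave, so only the endpoints matter. There it suffices that
$$y+0.268\le2^{s/2}/4\qquad\text{and}\qquad y+0.296\le3^{s/3}/4.$$
For $s=3$ these read $0.707\le1/\sqrt2$ and $0.735\le3/4$. For $s=4$ the left sides are below $0.8$ and the right sides are at least $1$.

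We now show by induction that $H\le1/540$ and $S\le\Phi$ on $[0,1]$. Planar duality exchanges series and parallel networks, and exchanges $T$ and $F$. Hence $P(q)=S(1-q)$. Since $1-q/j\ge1/2$ for $j\ge2$, the induction hypothesis gives
$$x+P(q/j)+H(q/j)\le y+f(1-q/j),$$
and (3.3) yields $S\le\Phi$ at the next step. The hypothesis and (4.2) also give $z\le1/4$ in (3.5). By (3.1), $H\le1/540$ at the next step. Thus $D(1/2)<\infty$, and (3.2) applies. ∎

*Proof of Proposition 2.1 in case* (A). If $s\ge4$, take $x=1/2$. Then $B(x)<\infty$ by Lemma 4.1, since $\tau\ge1$, and $\Psi(x)>2x=1$.

Suppose that $3\le s\le4$. Take $x_s=0.437\,\theta^{s-3}$, where $\theta=0.5/0.437$. Lemma 4.1 and Hölder's inequality give $B(x_s)<\infty$.

The blocks with at most five edges are the cycles, the theta graphs with path lengths $(1,1,2)$, $(1,1,3)$ and $(1,2,2)$, and the duals of these. Counting rootings,
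$$b_1=2,\qquad b_2=2^{-s},\qquad b_3=2\cdot3^{-s},$$
$$b_4=2\cdot4^{-s}+4\cdot5^{-s},\qquad b_5=2\cdot5^{-s}+10\cdot7^{-s}+10\cdot8^{-s}.$$
Let $\psi(s)=\sum_{k\le5}(2k-1)b_kx_s^k$. Then
$$\psi(3)\ge0.874+0.0716+0.0309+0.0161+0.0092>1.$$
The function $\psi$ is a positive combination of the exponentials $(\theta^k/\tau)^{s-3}$, so it is convex. Since $\log\theta>0.134$,
$$\psi'(3)\ge0.874\cdot0.134-0.072\cdot0.43-0.031\cdot0.70-0.017\cdot1.08-0.010\cdot1.41>0.$$
Hence $\Psi(x_s)\ge\psi(s)\ge\psi(3)>1$. ∎

### 4.2. A small or large weight per face

*Proof of Proposition 2.1 in case* (B). Duality gives $b_k(u)=u^kb_k(1/u)$, so it suffices to treat small $u$. Fix $s\ge2$. Constants $C$ below depend only on $s$.

Let $x=1-\varepsilon$, where $\varepsilon\in(0,1)$ is the unique solution of
$$\varepsilon=2u\sum_{k\ge2}(k-1)k^{-s}(1-\varepsilon)^k.\tag{4.3}$$
Counting only the single edge and the cycles, we find
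$$\Psi(x)\ge x+u\sum_{k\ge1}(2k-1)k^{-s}x^k>x+\varepsilon=1.$$

It remains to bound $D(1/2)$. As $u\to0$ we have $\varepsilon\to0$ and $u\le C\varepsilon$. If $s=2$, the series $\sum(k-1)k^{-s}$ diverges, so $u/\varepsilon\to0$. With $\sigma=\min(s,9/4)$, it follows in all cases that
$$\lambda:=u\,\varepsilon^{\sigma-3}\longrightarrow0.$$
Put $J=P+H$. We show by induction that, for small $u$,
$$J(0)\le3\varepsilon/4,\qquad J(1)\le\varepsilon^{2\sigma/3-1}.\tag{4.4}$$

Assume (4.4). By convexity $J(q/j)\le3\varepsilon/4+J(1)/j$, so $(x+J(q/j))^j\le Ce^{-j\varepsilon/4}$. Then (3.3) gives
$$D(q)\le C\varepsilon^{\sigma\min(q,2/5)-1}\quad(q\ge1/3),\qquad D(q)\le C\quad(q\ge2/3).\tag{4.5}$$
Let $D^\circ$ be the part of $D$ coming from networks which are not paths. Inequality (3.3) was proved term by term, and paths account for the terms $j^{-sq}x^j$. Subtracting these,
$$D^\circ(2/3)\le J(2/3)+C\sum_{j\ge2}j^{-2\sigma/3}\big(j\varepsilon+J(1)\big)e^{-j\varepsilon/4}\le C\varepsilon^{2\sigma/3-1}.$$

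Consider parallel networks at the next step. By (4.3), those made of two paths contribute at most $\varepsilon/2$ to $P(0)$. For any two branches,
$$T=T_1F_2+F_1T_2\ge\big(T_1^{1/3}F_1^{2/3}\big)\big(T_2^{2/3}F_2^{1/3}\big).$$
The other networks with two branches therefore contribute at most $2uD^\circ(2/3)D(1/3)\le C\lambda\varepsilon$. By (3.4) and (4.5), those with three or more branches contribute at most $Cu^2$, and $P(1)\le Cu$. Thus
$$P(0)\le\varepsilon/2+o(\varepsilon),\qquad P(1)=o\big(\varepsilon^{2\sigma/3-1}\big).$$

For polyhedral networks, note that $c_k\le4^k$ and $\lambda\le C\varepsilon^{\sigma-2}$. From (3.5) and (4.5),
$$H(1)\le\varepsilon^{1-\sigma/3}\sum_{k\ge6}(C\lambda^{1/3})^k\le C\lambda^2\varepsilon^{1-\sigma/3}\le C\lambda\,\varepsilon^{2\sigma/3-1}.$$

For $H(0)$ we need more care. Fix $G$ with $k$ edges, and let $q_e$ be given by Lemma 3.2 for $G\setminus e_0$. Put $r=k-|V(G)|=\sum q_e$. We claim that
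$$\frac52\sum_e(q_e-2/5)_+\le\sum_{w\in V(G)}(\deg w-3)=3r-k.\tag{4.6}$$
By the last assertion of Lemma 3.2, $\sum(q_e-2/5)_+$ is the sum of $3m/5-v+1$ over the components of $\{e:q_e>2/5\}$, where a component has $m$ edges and $v$ vertices. If this quantity is positive, then $v\ge4$ because $G$ is simple, and so $m\ge v+1$. In that case
$$\tfrac52(3m/5-v+1)\le2m+2-3v.$$
The degrees in $G$ of the vertices of the component sum to at least $2m+2$. Indeed, either the component spans $G$ and misses $e_0$, or at least two edges leave it. Summing over the components proves (4.6).

By (3.8), (4.5) and (4.6), the contribution of $G$ to $H(0)$ is at most
$$C^ku^r\varepsilon^{\sigma r-(3r-k)-(k-1)}=C^k\lambda^r\varepsilon\le(C\lambda^{1/3})^k\varepsilon.$$
Hence $H(0)\le C\lambda^2\varepsilon$. For small $u$, the four bounds on $P(0)$, $P(1)$, $H(0)$ and $H(1)$ give (4.4) at the next step. So $D(1/2)<\infty$ by (4.5), and (3.2) completes the proof. ∎

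## 5. Proof of Theorem 1.1

For a node $w$ of $\mathbf t_n$, let $\pi(w)\in V(M_n)$ be the root vertex of the submap encoded by $w$ and its descendants. The nonroot nodes correspond to the corners of the blocks, so exactly $\deg(v)$ of them are sent to each vertex $v$. Write $\operatorname{dist}$ for the distance in $\mathbf t_n$. The first lemma follows the method of [11, 28].

**Lemma 5.1.** *There are $\lambda_1,\lambda_2>0$ with the following property. For each $\varepsilon>0$ there is $C$ such that, with probability tending to $1$, all nodes $w,w'$ satisfy*
$$\big|d_n(\pi(w),\pi(w'))-\lambda_1\operatorname{dist}(w,w')\big|\le\varepsilon\operatorname{dist}(w,w')+C\log n.$$
*The same holds with $R_n$ and $\lambda_2$ in place of $d_n$ and $\lambda_1$.*

*Proof.* Each nonroot node determines a pair: the block of its parent, and a corner of that block. Let $\ell$ be the distance in the block from its root vertex to that corner. Distances add across cut vertices. So if $w'$ is an ancestor of $w$, then $d_n(\pi(w),\pi(w'))$ is the sum of $\ell$ along the line between them. For two general nodes, it differs from the sum along the two lines to their last common ancestor by at most twice the size of that ancestor's block.

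Give the pair $(\mathbf b,\text{corner})$ the mass $W(\mathbf b)x_*^{|\mathbf b|}/B(x_*)$. This is a probability law, since $\mathbb E\xi=1$. In the unconditioned tree, the expected number of nodes at height $h$ whose ancestral sequence of pairs lies in a given set equals the probability of that set for $h$ independent pairs with this law.

Under this law $|\mathbf b|$, and hence $\ell$, has an exponential moment. Put $\lambda_1=\mathbb E\ell>0$. Chernoff's bound gives $\eta>0$ such that
$$\mathbb P\big(|\ell_1+\dots+\ell_j-\lambda_1j|>\varepsilon j+y\big)\le2e^{-\eta y}\qquad\text{for all }j\ge1,\ y\ge0.$$
Take $y$ to be a large multiple of $\log n$, sum over $j\le h\le2n$, and divide by the probability in (2.2). With probability tending to $1$, no line of $\mathbf t_n$ violates the bound. In the same way, no block has more than $C\log n$ edges. This proves the lemma for $d_n$.

Effective resistances also add across cut vertices, and they are bounded by distances. The same proof therefore applies to $R_n$. ∎

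**Lemma 5.2.** *For each $\varepsilon>0$ there is $K$ such that the following holds for all $n$, with probability at least $1-\varepsilon$. For every power of two $h\le\sqrt n$, the tree $\mathbf t_n$ is covered by at most $K(\sqrt n/h)^3$ balls of radius $3h$.*

*Proof.* Let $\mathbf t_n^h$ consist of the root and of the nodes which have a descendant $h$ generations below them. Every node is within distance $h$ of this subtree. A tree with $m$ nodes is covered by at most $1+m/h$ balls of radius $2h$, centred on a maximal set of nodes at mutual distances greater than $2h$. It thus suffices to bound the size of $\mathbf t_n^h$.

The nodes whose fringe subtree has more than $n$ nodes lie on one ancestral line. Their number is $O(\sqrt n)$ in probability, by (5.1) below. Let $Y_h$ count the other nodes of $\mathbf t_n^h$.

Put $N=2n+1$. By the cycle lemma, the expected number of fringe subtrees equal to a given tree $t'$ with $m\le n$ nodes is
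$$N\,\mathbb P(\mathbf t=t')\,\frac{\mathbb P(\Xi_{N-m}=N-m)}{\mathbb P(\Xi_N=N-1)}\le Cn\,\mathbb P(\mathbf t=t').$$
By Kolmogorov's estimate, $\mathbf t$ has height at least $h$ with probability $O(1/h)$. Hence $\mathbb EY_h\le Cn/h$, and
$$\mathbb P\big(Y_h/h>K(\sqrt n/h)^3\big)\le \frac{Ch}{K\sqrt n}.$$
The sum of these bounds over the powers of two $h\le\sqrt n$ is $O(1/K)$. ∎

*Proof of Theorem 1.1.* Part 1 is (2.2). For part 2, traverse the contour of $\mathbf t_n$ in unit time. Let $w_n(t)$ be the end farther from the root of the edge traversed at time $t$, and put $v_n=\pi\circ w_n$. This function spends time $\deg(v)/2n$ at each vertex $v$. Aldous' theorem [2] states that

$$n^{-1/2}\operatorname{dist}(w_n(t),w_n(t'))\longrightarrow\sqrt{8/\operatorname{Var}\xi}\;\delta_{\mathbf e}(t,t')\tag{5.1}$$

in distribution, uniformly in $t,t'$. Together with Lemma 5.1, this gives the joint convergence of the first two coordinates.

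Given $M_n$, each coordinate of $X_n$ is a centred Gaussian field with covariance
$$\tfrac12\big(R_n(o,v)+R_n(o,v')-R_n(v,v')\big).$$
The finite-dimensional distributions of the third coordinate therefore converge, jointly with the first two.

For tightness, consider the metric $\rho=(n^{-1/2}R_n)^{1/2}$. On the events of Lemmas 5.1 and 5.2, $V(M_n)$ is covered by at most $K'\eta^{-6}$ balls of $\rho$-radius $\eta$, for every $\eta\le1$. For $\eta\ge n^{-1/6}$ this follows by taking $h$ of order $\eta^2\sqrt n$. For smaller $\eta$ it holds because there are at most $n+1$ vertices. On these events, Dudley's entropy bound gives
$$\mathbb E\Big[\max_{\rho(v,v')\le\eta}n^{-1/4}|X_n(v)-X_n(v')|\ \Big|\ M_n\Big]\le C\int_0^\eta\sqrt{\log(K'y^{-6})}\,dy,$$
which tends to $0$ with $\eta$. Moreover, $\rho(v_n(t),v_n(t'))$ converges uniformly to a continuous function which vanishes on the diagonal. The third coordinate is thus asymptotically equicontinuous, and the theorem follows. ∎

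## 6. Proof of Theorem 1.2

Tutte's bijection sends maps with $n$ edges to quadrangulations with $n$ faces, and blocks to simple quadrangulations. The decomposition of Section 2 then takes the following form [29, 17]. A quadrangulation is obtained, in exactly one way, from a simple one with $k$ faces by treating each of its $2k$ edges as follows. Either leave the edge alone, or open it into a digon and glue in a quadrangulation opened along its root edge. We place the root vertex of the inserted quadrangulation at the end of the edge nearer to the root vertex of the simple one.

Let $W(Q)$ be the number of plaquette surfaces on the quadrangulation $Q$. By the symmetries of $\mathbb Z^d$, this weight is the product of the weights of the simple components. Let $b_k$ now be the total weight of the simple quadrangulations with $k$ faces.

**Lemma 6.1.** *If $d$ is large, then* (2.1) *holds with $x^2=1/(4d-4)$.*

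Given the lemma, Section 2 applies. We will see that $b_2>0$ and that $b_k=0$ for odd $k$, so (2.2) holds along even $n$.

Each component is isometrically embedded in $Q$, since an excursion through a digon can be replaced by an edge. By our rooting convention, distances from a root vertex add along ancestral lines. For two general nodes, the error is again at most a constant times the size of the component at their last common ancestor. So Lemma 5.1 holds for the graph distance, with the same proof. Every vertex is within distance one of some $\pi(w)$, and Theorem 1.2 follows from (5.1).

*Proof of Lemma 6.1.* Put $\Delta=2d-2$, so that $\Delta x^2=1/2$. The only simple quadrangulation with two faces is the 4-cycle, and its weight is $\Delta$. Hence $\Psi(x)\ge3\Delta x^2>1$.

Let $Q$ be simple, with $k$ faces and $W(Q)>0$. Its dual is a 4-regular map with no cut of two edges. By going straight at each vertex, we view the dual as a system of $L$ closed curves with $k$ crossings.

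In a plaquette surface, all edges crossed by one curve are translates of the same unit vector, and the two vectors at a crossing are orthogonal. The curves are therefore simple. The vectors determine the surface, and the curves can be ordered, starting from the root edge, so that each crosses an earlier one. Thus $W(Q)\le\Delta^{L-1}$.

Two curves cross an even number of times, so $k$ is even. Form a connected multigraph $I$ on the set of curves, with one edge for every two crossings between a pair of curves. Its cycle rank is $r=k/2-L+1$, and
$$W(Q)x^k\le2^{-k/2}\Delta^{-r}.\tag{6.1}$$

Suppose $k>2$. A curve with only two crossings would produce a cut of two edges, so $I$ has minimum degree at least two. Hence $r\ge1$, and the vertices of $I$ of degree at least three have total degree at most $6(r-1)$.

Call a curve *plain* if it has exactly four crossings, two with each of two mutually disjoint curves. A vertex of degree two in $I$ which is not plain lies on a cycle of length two or three. Either this cycle is all of $I$, or the vertex is adjacent to one of degree at least three. So only $O(r)$ crossings lie on curves which are not plain.

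On a plain curve, the two crossings with either neighbour are consecutive, because the neighbours are disjoint. Two plain curves which cross therefore bound a face of degree two, which we call a *lens*.

Consider a plain curve $\gamma$ whose two neighbours are plain. Its two lenses lie on the same side of $\gamma$, since otherwise the two edges of $\gamma$ joining them would form a cut. That side of $\gamma$ then consists of the two lenses and a face of degree four between them. Consecutive lenses thus form a ladder with doubled rungs, which is determined by its length.

If a ladder closes up, it is the whole map, and there is at most one such unrooted map for each $k$. Otherwise there are $O(r)$ maximal ladders, because each ends next to a curve which is not plain. Shortening every ladder to a single lens leaves a 4-regular map with $O(r)$ vertices, and there are at most $C^r$ such maps. To recover $Q$, we specify the number of removed lenses at each of $O(r)$ faces, and one of at most $4k$ roots. The removed lenses number at most $k/2$ in total.

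Since $4k\,2^{-k/2}\le C(2/3)^{k/2}$, summing (6.1) gives
$$\sum_{k>2}b_kx^k\le C+\sum_{r\ge1}\Delta^{-r}C^r\Big(\sum_{j\ge0}(2/3)^j\Big)^{Cr},$$
with an absolute constant $C$. This is finite when $\Delta$ is large. ∎

## 7. Conclusions

The determinant weight by itself turns large planar maps into Brownian trees once $c\ge6$. This covers most of the interval $1<c<25$ considered in [19], as well as the critical dimension $26$ of the bosonic string. Theorem 1.1 includes the resistance metric and the degree measure. Croydon's theorem on resistance forms [10] therefore shows also that simple random walk on $M_n$, run for times of order $n^{3/2}$, converges to Brownian motion on the Brownian tree.

The number $6$ has no intrinsic meaning. Lemma 3.2 gains a factor of at most $e^{1/e}\approx1.44$ per edge, while the number of spanning trees of a large square grid grows by about $1.79$ per edge. A better inequality should lower the threshold. We do not expect this method to reach $c=1$, where the scenario of [14] suggests that the collapse sets in only at extremely large sizes.

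It would also be interesting to treat ensembles without cut vertices, such as simple triangulations. There the number of spanning trees does not factorize over the pieces, and the tree of pieces would have to carry their effective conductances as types.

## Appendix: The numerical sums

We verify (4.1). Here $y=0.439$ for $s=3$, and $y=0.502$ for $s=4$. The numbers
$$t_j=y+0.134\cdot0.365^{\,1-2q/j}$$
decrease with $j$, so
$$\Phi(q)\le\sum_{j=2}^5j^{-sq}\,t_j^{\,j}+6^{-sq}\frac{t_6^{\,6}}{1-t_6}.$$
The table lists these five terms, each rounded upward.

| $s$ | $q$ | $j=2$ | $j=3$ | $j=4$ | $j=5$ | $j\ge6$ | total |
|---|---|---|---|---|---|---|---|
| 3 | 1/3 | 0.1288 | 0.0418 | 0.0153 | 0.0060 | 0.0048 | 0.1967 |
| 3 | 1/2 | 0.0956 | 0.0252 | 0.0080 | 0.0028 | 0.0021 | 0.1337 |
| 3 | 1 | 0.0411 | 0.0057 | 0.0012 | 0.0003 | 0.0002 | 0.0485 |
| 4 | 1/3 | 0.1292 | 0.0413 | 0.0155 | 0.0064 | 0.0062 | 0.1986 |
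| 4 | 1/2 | 0.0850 | 0.0207 | 0.0064 | 0.0023 | 0.0020 | 0.1164 |
| 4 | 1 | 0.0253 | 0.0027 | 0.0005 | 0.0002 | 0.0001 | 0.0288 |
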